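\documentclass[reqno,oneside,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{mthm}{Theorem}
\newtheorem{mcor}[mthm]{Corollary}
\renewcommand{\themthm}{\Alph{mthm}}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}

\def\C{\mathbf{C}}\def\R{\mathbf{R}}\def\Z{\mathbf{Z}}\def\PP{\mathbf{P}}
\def\F{{\mathsf{F}}}\def\Aut{{\mathsf{Aut}}}\def\Out{{\mathsf{Out}}}
\def\Hom{{\mathsf{Hom}}}\def\Epi{{\mathsf{Epi}}}
\def\GL{{\mathsf{GL}}}\def\UU{{\mathsf{U}}}\def\PU{{\mathsf{PU}}}
\def\mes{{\mathrm{m}}}\def\cO{{\mathcal O}}\def\cN{{\mathcal N}}\def\cY{{\mathcal Y}}
\def\fg{{\mathfrak g}}\def\fl{{\mathfrak l}}\def\fe{{\mathfrak e}}
\numberwithin{equation}{section}

\begin{document}

\title[$\Aut(\F_n)$-action on $\Hom(\F_n;G)$ for $n\geq 3$]
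{Representations into a compact group: the dynamics of $\Aut(\F_n)$ is rigid for every $n\geq 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every compact Lie group $G$ and every $n\geq 3$, we classify the orbit closures and the invariant probability measures of $\Aut(\F_n)$ on $\Hom(\F_n;G)$. All of them are algebraic, as Gelander conjectured for measures. This was known when $n$ is large compared to $G$, and it is false for $n=2$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Nielsen classes}
Let $\F_n$ be the free group with basis $a_1,\ldots,a_n$, and let $G$ be a compact Lie group. Evaluation on the basis identifies $\Hom(\F_n;G)$ with $G^n$. The action of $\Aut(\F_n)$ by precomposition is then generated by the Nielsen moves: permute the entries, invert one of them, or multiply one of them by another.

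This action has two evident invariants. The first is the closure $H_\rho$ of $\rho(\F_n)$; we write $\Epi(\F_n;H)$ for the set of $\rho$ with $H_\rho=H$. To describe the second, let $H^\circ$ be the identity component of $H$, set $H^\#=H/H^\circ$, and let $\rho^\#\colon\F_n\to H^\#$ be the homomorphism induced by $\rho\colon \F_n\to H$. A {\bf Nielsen class} of $H^\#$ is an orbit $\cO$ of $\Aut(\F_n)$ in the finite set $\Epi(\F_n;H^\#)$. The set
\[
\Hom_\cO(\F_n;H)=\{\rho\in\Hom(\F_n;H)\;;\;\rho^\#\in\cO\}
\]
is an invariant union of connected components of $H^n$. Restricting the Haar measure of $H^n$ to it and normalizing, we get an invariant probability measure $\mes_{H,\cO}$.

\subsection{Rigidity of the dynamics}
Our main result says that there is no other invariant.

\begin{mthm}\label{thm:main}
Let $G$ be a compact Lie group and let $n\geq 3$.
\begin{enumerate}[\rm (1)]
\item The orbit closure of any $\rho\in\Hom(\F_n;G)$ is $\Hom_\cO(\F_n;H_\rho)$, where $\cO$ is the Nielsen class of $\rho^\#\colon \F_n\to H_\rho^\#$.
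\item For every closed subgroup $H\subset G$ and every Nielsen class $\cO$ of $H^\#$, the set $\Hom_\cO(\F_n;H)$ is an orbit closure.
\item The map $(H,\cO)\mapsto\mes_{H,\cO}$ is a bijection from these pairs onto the ergodic $\Aut(\F_n)$-invariant probability measures on $\Hom(\F_n;G)$.
\end{enumerate}
\end{mthm}

In particular, if $G$ is connected, the action on $\Epi(\F_n;G)$ is minimal and uniquely ergodic. This proves Conjectures~2.6 and~2.7 of~\cite{Ge24}. The bound $n\geq 3$ is optimal: for $n=2$ and $G={\mathsf{SU}}_2$, the trace of $\rho([a_1,a_2])$ is a non-constant invariant function.

Gelander~\cite{Ge08} proved that the Haar measure is ergodic when $G$ is connected and $n\geq 3$. Cantat, Dupont and Martin-Baillon~\cite{CDM} obtained Theorem~\ref{thm:main} for $G\subset\GL_m(\C)$ and $n\geq 2m^2\log_2(m)+3m^2+10^3$. More recently, Avni and Gelander~\cite[\S4.5]{AG} announced further quantitative results on invariant measures and dense orbits, obtained by redundancy methods. The measures $\mes_{H,\cO}$ appear there, as the only ergodic measures that can charge the set of $2$-redundant representations.

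In the range of~\cite{CDM} each $H^\#$ has a single Nielsen class, so $\cO$ does not appear in the statement. By Theorem~\ref{thm:main}, whether this simpler form holds is purely a question on finite groups. We answer it up to a factor of about $3/2$.

\begin{mcor}\label{cor:stable}
There is an absolute constant $c$ with the following property. If $G\subset\GL_m(\C)$ is compact and
\[
n\geq \tfrac32 m+c\log^2(2m),
\]
then the orbit closures are the sets $\{\rho\in H^n\,;\,\rho^\#\text{ is onto}\}$, for $H\subset G$ closed, and the ergodic invariant probability measures are the normalized Haar measures on these sets.
\end{mcor}

For $G=\UU_m$ this conclusion fails whenever $n\leq m$, because the determinant, taken up to sign, separates two Nielsen classes of $(\Z/5\Z)^n$. We do not determine the exact threshold in Corollary~\ref{cor:stable}, and we prove nothing towards Wiegold's conjecture on generating triples of finite simple groups.

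\subsection{Invariant subvarieties}
A representation is {\bf redundant} if some proper free factor has dense image in $H_\rho$. The argument of~\cite{CDM} starts by showing that all representations are redundant. For fixed $n$ this is false in general (Example~\ref{eg:torus}), and we replace it by a statement on the real algebraic set $G^n$.

\begin{mthm}\label{thm:alg}
Let $G$ be a compact Lie group and let $n\geq 3$. Let $Y\subset G^n$ be an irreducible algebraic subset with finitely many images under $\Aut(\F_n)$. If $Y$ meets $\Epi(\F_n;G)$, then $Y$ is a connected component of $G^n$.
\end{mthm}

To prove it, we show by an infinitesimal computation that, at a generic point of $Y$, the closures of all free factors of rank $n-1$ have the same identity component. Dividing by this normal subgroup, we are led to a problem of Burnside type.

\begin{mthm}\label{thm:finite}
Let $n\geq 3$ and let $\rho\colon\F_n\to\UU_m$ be a homomorphism. If the images of the proper free factors of $\F_n$ are finite of bounded order, then $\rho(\F_n)$ is finite.
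\end{mthm}

Here we view $\F_n$ as the fundamental group of a sphere with $n+1$ punctures, and let one puncture move. The ingredients are (1) the maximum principle, applied to the volume of a space of representations for the Hodge metric, and (2) a theorem of Lasell and Ramachandran~\cite{LR}. A model for Theorem~\ref{thm:finite} is the result of Boggi, Putman and Salter~\cite{BPS} that the rational homology of a finite cover of a surface is spanned by loops lying over pairs of pants; its proof also uses Hodge theory.

Section~\ref{sec:applications} contains two more applications: every dense representation in a connected semisimple compact group is redundant, and unitary representations with a finite $\Out(\F_n)$-orbit have finite image. Section~\ref{sec:finite} is needed only for Corollary~\ref{cor:stable}, and it is the only place where the classification of finite simple groups is used.

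\section{Finite groups}\label{sec:finite}

\subsection{Simple sections}
Call a group {\bf $m$-linear} if it is a quotient of a finite subgroup of $\GL_m(\C)$. This property passes to subgroups and quotients. We use the following facts; implied constants are absolute.
\begin{enumerate}[\rm (a)]
\item An $m$-linear group is generated by $\lfloor 3m/2\rfloor$ elements~\cite{KR}.
\item A non-abelian simple $m$-linear group embeds in ${\mathsf{PGL}}_{m'}(\C)$ with $m'\leq m$, or in ${\mathsf{Sp}}_{2a}(\mathbf F_2)$ with $2^a\leq m$~\cite{FT}.
\item A simple group of Lie type of rank $l$ over $\mathbf F_q$ has order $q^{O(l^2)}$. If it embeds in ${\mathsf{PGL}}_{m'}(\C)$, then $l\log q=O(\log m')$~\cite{LS}.
\item A finite simple group $S$ is $2$-generated, so $|\Aut(S)|\leq |S|^2$. A $6$-transitive subgroup of the symmetric group $\mathsf S_r$ contains $\mathsf A_r$. Both are standard consequences of the classification.
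\end{enumerate}

\begin{lem}\label{lem:omega}
Let $S$ be a non-abelian simple $m$-linear group. Then $\Aut(S)$ acts on a non-empty set $\Omega_S$ with $\log|\Omega_S|=O(\log^2(2m))$, in such a way that every subgroup with an $S$-invariant orbit contains $S$.
\end{lem}

\begin{proof}
If $S=\mathsf A_r$ with $r\geq 8$, take the $6$-tuples of distinct points and use (d). Here $r=O(m)$ by (a), since $S$ contains $(\Z/3\Z)^{\lfloor r/3\rfloor}$. Otherwise, let $\Aut(S)$ act on itself by translations, and use (b), (c) and (d).
\end{proof}

\subsection{Transitivity}
The next proof combines Dunwoody's induction~\cite{Du} with the random subproducts of~\cite{BCFLS}.

\begin{thm}\label{thm:transitive}
There is an absolute constant $c$ such that $\Aut(\F_n)$ is transitive on $\Epi(\F_n;Q)$ whenever $Q$ is $m$-linear and $n\geq \frac32m+c\log^2(2m)$.
\end{thm}

\begin{proof}
Fix generators $h_1,\ldots,h_d$ of $Q$, with $d=\lfloor 3m/2\rfloor$. We show by induction on $|Q|$ that every generating tuple $(g_1,\ldots,g_n)$ can be moved to $(h_1,\ldots,h_d,1,\ldots,1)$. Let $M$ be a minimal normal subgroup. By induction, we can assume that $g_i\in h_iM$ for $i\leq d$ and $g_i\in M$ for $i>d$. Set $Q_j=\langle g_1,\ldots,g_j\rangle$, so that $Q_jM=Q$ for $j\geq d$.

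\smallskip
{\it Step 1.--} It suffices to achieve $Q_{n-1}=Q$ by moves among the last $n-d$ entries. Indeed, $g_n$ can then be replaced by $g_1^{-1}h_1$, and $g_1$ by $h_1$. The new tuple has the same form, so we can repeat this for $g_2,\ldots,g_d$, and finally replace the last $n-d$ entries by $1$.

As long as $Q_j\neq Q$, a permutation of the last $n-j$ entries ensures that $Q_{j+1}\neq Q_j$. If $M$ is abelian, then $Q_j\cap M$ is normal in $Q$, and we get $Q_{d+1}=Q$. So we assume $M=S^k$, with $S$ simple and non-abelian. Applying (a) to an elementary abelian subgroup gives $k\leq d$.

\smallskip
{\it Step 2.--} Through $\Aut(M)=\Aut(S)\wr\mathsf S_k$, the group $Q$ acts on $k$ disjoint copies of $\Omega_S$. Let $\Omega$ be an orbit, and suppose that $Q_j$ has $r\geq 2$ orbits in $\Omega$. Given one of them, there is a last index $i>j$ such that $g_i$ does not preserve it. Switching $\epsilon_i$, we see that at least half of the products $g_{j+1}^{\epsilon_{j+1}}\cdots g_n^{\epsilon_n}$, with exponents in $\{0,1\}$, fail to preserve it. Hence one such product fails to preserve at least $r/2$ of the orbits. Moves among the last $n-j$ entries put this product in position $j+1$, and then $Q_{j+1}$ has at most $3r/4$ orbits. So we can make $Q_j$ transitive on $\Omega$ with $j=d+O(\log|\Omega|)$.

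\smallskip
{\it Step 3.--} By Lemma~\ref{lem:omega}, the normalizer in $Q_j$ of a factor of $S^k$ now induces all inner automorphisms of that factor. Moreover, $Q_j$ permutes the factors transitively. Thus, for every subgroup $L\supset Q_j$, either $L\cap M$ is trivial or it projects onto each factor. In the second case it is a product of diagonal copies of $S$, indexed by a partition of the factors into blocks of equal size. When $L$ increases strictly, this partition is strictly refined, so the number of blocks at least doubles. Hence $1+\log_2k$ more entries suffice to generate $Q$. Altogether we used $d+O(\log^2(2m))$ entries.
\end{proof}

\section{Compact Lie groups}\label{sec:compact}

\subsection{Generic representations}
A compact Lie group $G$ is a real algebraic group, whose polynomial functions are the coefficients of its finite dimensional real representations. Every closed subgroup is the stabilizer of a vector in such a representation (see~\cite[Ch.~III]{BtD}). The group $\Aut(\F_n)$ acts on $G^n$ by polynomial automorphisms, and the irreducible components of $G^n$ are its connected components. An algebraic subset of $G^n$ is {\bf thin} if it contains none of them.

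Let $Y\subset G^n$ be an irreducible algebraic subset. We say that $\sigma\in Y$ is {\bf generic} in $Y$ if
\[
\dim W^{\sigma(B)}=\min_{\tau\in Y}\dim W^{\tau(B)}
\]
for every finite dimensional representation $W$ of $G$ and every finitely generated subgroup $B\subset\F_n$; the exponent denotes fixed vectors. The other points form a countable union of proper algebraic subsets of $Y$. A proper algebraic subset has smaller dimension, and the non-singular points of $Y$ form a non-empty manifold of dimension $\dim Y$ (see~\cite{BCR}). So, by Baire's theorem, there are non-singular generic points outside any given proper algebraic subset of $Y$.

\subsection{Deformations}
Endow the Lie algebra $\fg$ of $G$ with a $G$-invariant scalar product. Given $\sigma\in G^n$, we let $\F_n$ act on $\fg$ through $\mathrm{Ad}\circ\sigma$. The velocity of a smooth path $(\sigma_s)$ with $\sigma_0=\sigma$ is the cocycle
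\[
u(w)=\tfrac{d}{ds}\big|_{s=0}\,\sigma_s(w)\sigma(w)^{-1},\qquad u(ww')=u(w)+w\,u(w').
\]

\begin{lem}\label{lem:deform}
Let $\sigma$ be generic in $Y$, and let $u$ be the velocity at $\sigma$ of a smooth path contained in $Y$. Let $B\subset \F_n$ be a finitely generated subgroup, $\fl$ the Lie algebra of $L=\overline{\sigma(B)}$, and $p\colon\fg\to\fl^\perp$ the orthogonal projection. There is $z\in\fl^\perp$ such that $p(u(b))=z-bz$ for all $b\in B$.
\end{lem}

\begin{proof}
Write $L$ as the stabilizer of a vector $\xi$ in a representation $W$. The space $W^{\sigma_s(B)}$ is the kernel of a matrix that depends smoothly on $s$. Near $s=0$, its dimension cannot increase, by semi-continuity, and it cannot decrease, by genericity. So there is a smooth path $\xi_s\in W^{\sigma_s(B)}$ with $\xi_0=\xi$. Differentiating $\sigma_s(b)\xi_s=\xi_s$ gives
\[
u(b)\xi=\dot\xi-\sigma(b)\dot\xi.
\]
The map $v\mapsto v\xi$ from $\fg$ to $W$ is $L$-equivariant, with kernel $\fl$. Since $L$ is compact, there is an $L$-equivariant linear map $r\colon W\to\fl^\perp$ with $r(v\xi)=p(v)$. Take $z=r(\dot\xi)$.
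\end{proof}

\subsection{Free factors of corank one}
Set $B_n=\langle a_1,\ldots,a_{n-1}\rangle$.

\begin{lem}\label{lem:generic}
If $n\geq 3$ and $\sigma$ is generic in a connected component of $G^n$, then $\overline{\sigma(B_n)}$ contains $G^\circ$.
\end{lem}

\begin{proof}
In Lemma~\ref{lem:deform}, the values $u(a_k)$ are now arbitrary. So the map $z\mapsto(z-a_kz)_{k<n}$ from $\fl^\perp$ to $(\fl^\perp)^{n-1}$ is onto. Since $n-1\geq 2$, we get $\fl^\perp=0$.
\end{proof}

\begin{lem}\label{lem:open}
Let $n\geq 3$ and let $O\subset G^\circ$ be open and non-empty. There is a thin set $Z_O$ such that $\sigma(B_n)$ meets $O$ for every $\sigma\in G^n\setminus Z_O$.
\end{lem}

\begin{proof}
By the Stone--Weierstrass theorem, there is a polynomial function $f$ on $G$ that vanishes outside $G^\circ$, is $\leq 0$ on $G^\circ\setminus O$, and has mean $1$ on $G^\circ$. The right translates of $f-\mathbf 1_{G^\circ}$ have mean $0$ on each component of $G$. So they span a finite dimensional representation $W$ with $W^{G^\circ}=0$. The algebraic set $Z_O=\{\sigma\,;\,W^{\sigma(B_n)}\neq 0\}$ is thin by Lemma~\ref{lem:generic}.

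Let $\sigma\notin Z_O$ and $L=\overline{\sigma(B_n)}$. The average of the $L$-translates of $f-\mathbf 1_{G^\circ}$ is zero. Evaluating it at $1$, we get $\int_Lf=\int_L\mathbf 1_{G^\circ}>0$. Thus $L$ meets $O$, and so does $\sigma(B_n)$.
\end{proof}

\section{A finiteness theorem}\label{sec:burnside}

This section proves Theorem~\ref{thm:finite}. Throughout, $n\geq 3$.

\subsection{The group $\Lambda$}
Let $M$ bound the orders of the images of the proper free factors. Let $K$ be the intersection of all normal subgroups of $\F_n$ of index $\leq M$. It is a characteristic subgroup of finite index $D$. Define
\[
\Lambda=\F_n\big/\big\langle K\cap B\;;\; B \text{ a proper free factor of }\F_n\big\rangle .
\]
The subgroup we divide by is characteristic, so $\Aut(\F_n)$ acts on $\Lambda$. Each proper free factor $B$ has an image of order $\leq D$ in $\Lambda$. Composing a retraction $\F_n\to B$ with $\rho$, we see that $K\cap B\subset\ker\rho$; hence $\rho$ factors through $\Lambda$. It therefore suffices to show that \emph{every irreducible representation $\Lambda\to\UU_m$ has finite image}, for every $m$.

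\subsection{A family of curves}\label{par:family}
Let $S$ be the complement of $n$ points $p_1,\ldots,p_n$ in $\PP^1(\C)$, and set $\Sigma_t=S\setminus\{t\}$ for $t\in S$. A {\bf marking} is any isomorphism $\pi_1(\Sigma_t)\simeq\F_n$. Let $C_t$ be the compact Riemann surface obtained by filling in the punctures of the cover of $\Sigma_t$ defined by $K$. It does not depend on the marking. Over a disk $\Delta\subset S$, the $C_t$ form a holomorphic family, and a marking at one point extends to a continuous family of markings.

A simple loop around a puncture of $\Sigma_t$ generates a proper free factor. So, given a marking, the map $K\to\Lambda$ factors through a homomorphism $\pi_1(C_t)\to\Lambda$, whose image has finite index.

To study $\Sigma_t$ for $t$ close to $p_i$, choose a coordinate $z$ on $\PP^1(\C)$ such that $p_i=0$ and $|p_j|>1$ for $j\neq i$. For $0<|t|<1/4$, set
\[
\Sigma'_t=\Sigma_t\cap\{|z|<1\},\qquad \Sigma''_t=\Sigma_t\cap\{|z|>2|t|\},
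\]
and let $A_t$ be the annulus $\Sigma_t'\cap\Sigma_t''$. Take $z=3/4$ as base point. By van Kampen's theorem there is a marking, which we call {\bf adapted}, such that
\[
\pi_1(\Sigma_t')=B':=\langle a_1,a_2\rangle,\quad \pi_1(\Sigma_t'')=B'':=\langle a_2,\ldots,a_n\rangle,\quad \pi_1(A_t)=\langle a_2\rangle .
\]
Both $B'$ and $B''$ are proper free factors, because $n\geq 3$.

\subsection{The Hodge norm}
Let $V$ be a finite dimensional real orthogonal representation of $\Lambda$. Given a marking, $V$ defines a flat bundle on $C_t$. The map $H^1(\Lambda;V)\to H^1(C_t;V)$ is injective, since the image of $\pi_1(C_t)$ has finite index. For $u\in H^1(C_t;V)$, let $\|u\|_t$ be the smallest $L^2$-norm of a closed $V$-valued $1$-form representing $u$. This is the norm of the harmonic representative, and it comes from a scalar product $\langle\cdot,\cdot\rangle_t$. For a cocycle $u\colon\Lambda\to V$, set $|u|^2=\sum_i|u(a_i)|^2$.

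\begin{lem}\label{lem:hodge}
The Hodge norm has the following properties.
\begin{enumerate}[\rm (1)]
\item For $0<|t|<1/4$ and an adapted marking, every cocycle $u\colon \Lambda\to V$ satisfies
\[
\|u\|_t^2\leq \frac{8\pi D^3}{\log(1/|2t|)}\,|u|^2 .
\]
\item Over a disk $\Delta\subset S$, the ratio $\|u\|_{t'}/\|u\|_t$ tends to $1$ as $t'\to t$, uniformly in $V$ and in the non-zero class $u$.
\item If $u_1,\ldots,u_k\in H^1(\Lambda;V)$ are linearly independent, then the function $t\mapsto\log\det(\langle u_i,u_j\rangle_t)$ is subharmonic on $\Delta$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $v'$ be the average of $u$ over the image of $B'$ in $\Lambda$. The cocycle relation gives $u(w)=v'-wv'$ for $w\in B'$. Each element of this image is a word of length $\leq D$ in $a_1,a_2$, so $|v'|\leq D|u|$. Define $v''$ in the same way from $B''$. The vector $v=v'-v''$ is fixed by $a_2$, so it defines a flat section over $A_t$, and $|v|\leq 2D|u|$.

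Let $\chi$ be the continuous function which equals $\log|z|/\log|2t|$ on $A_t$ and is locally constant elsewhere. By the Mayer--Vietoris sequence, the class of $u$ on $\Sigma_t$ is represented by $\pm v\,d\chi$. This form vanishes near the punctures, and removing finitely many points from $C_t$ induces an injective map on $H^1$. So its pull-back represents $u$ on $C_t$. The estimate follows, because the cover has degree $D$ and $\int|d\chi|^2=2\pi/\log(1/|2t|)$.

\smallskip
(2) In a smooth trivialization of the family $(C_t)$, the conformal structures vary continuously. The $L^2$-norm of a $1$-form depends only on the conformal structure, and it changes by a factor controlled by the quasi-conformal distortion.

\smallskip
(3) Let $\omega(\alpha,\beta)=\int\alpha\wedge\beta$ be the symplectic form on $H^1(C_t;V)$ given by the scalar product of $V$. In the situation of (1), all classes of $H^1(\Lambda;V)$ have representatives of the form $v\,d\chi$, so $H^1(\Lambda;V)$ is isotropic. This holds for every $V$, hence for every marking. It then holds for every $t\in S$, since $\omega$ is topological. So there is a symplectic basis $(e_a,f_a)$ of $H^1(C_t;V)$, constant over $\Delta$, with $\omega(e_a,f_b)=\delta_{ab}$ and $e_i=u_i$ for $i\leq k$.

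By Hodge theory, the holomorphic forms with values in $V\otimes\C$ make up a Lagrangian subspace $H^{1,0}_t$ of $H^1(C_t;V)\otimes \C$, on which $i\omega(\eta,\bar\eta)=\|\eta\|_t^2$. This subspace depends holomorphically on $t$: its dimension is constant, so it has local holomorphic frames, and their periods are holomorphic. By positivity, it is transverse to the complex span of the $e_a$. Thus it has a basis
\[
\eta_a=f_a-\sum_bZ_{ab}(t)e_b,
\]
where $Z(t)$ is symmetric and holomorphic in $t$. The Gram matrix of this basis is $2P$, where $P=\mathrm{Im}\,Z(t)$. For a real class $u=\sum y_ae_a$, we get
\[
\|u\|_t^2=2\sup_{0\neq \eta\in H_t^{1,0}}\frac{|\omega(u,\eta)|^2}{\|\eta\|_t^2}=y^{\mathsf T}P^{-1}y .
\]
So the Gram matrix of $u_1,\ldots,u_k$ is the upper left $k\times k$ block of $P^{-1}$. Its inverse is the Schur complement, that is, the matrix of the quadratic form
\[
y\in\R^k\longmapsto\min_{y'}\;(y,y')^{\mathsf T}P\,(y,y').
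\]
This matrix is a concave function of $P$, and $\log\det$ is concave and increasing on positive matrices. Therefore $\log\det(\langle u_i,u_j\rangle_t)$ is a convex function of $P$. The entries of $P$ are harmonic in $t$, and Jensen's inequality concludes the proof.
\end{proof}

\subsection{Rigidity of unitary representations}

\begin{pro}\label{pro:rigid}
For each $m$, there are only finitely many conjugacy classes of irreducible representations $\Lambda\to\UU_m$.
\end{pro}

\begin{proof}
{\it Step 1.--} These representations form a semi-algebraic set $R\subset\UU_m^n$, which we can assume to be non-empty. The group $\PU_m$ acts freely on it; set $k=\dim R-\dim\PU_m$. By semi-algebraic choice~\cite[Ch.~6]{vdD}, some semi-algebraic subset $R_0\subset R$ meets each conjugacy class exactly once, and then $\dim R_0=k$. If $k=0$, then $R_0$ is finite. We assume $k\geq 1$ and seek a contradiction.

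Let $R^*$ be the non-empty set of points near which $R$ is a smooth submanifold of dimension $\dim R$. It is invariant under conjugation and under $\Aut(\F_n)$. So $\cY=R^*/\PU_m$ is a manifold of dimension $k$, on which $\Aut(\F_n)$ acts by diffeomorphisms. Its tangent space at the class of $\rho$ is a subspace of $H^1(\Lambda;V)$, where $V$ is the Lie algebra of $\UU_m$ with the action $\mathrm{Ad}\circ\rho$.

The bi-invariant metric of $\UU_m^n$ induces a quotient metric on $\cY$: the length of a class is the minimum of $|u|$ over the cocycles $u$ in it. Let $\mathrm{vol}(\cY)$ be the total volume. The projection $R_0\cap R^*\to\cY$ is onto and does not increase $k$-dimensional Hausdorff measure. A bounded semi-algebraic set of dimension $k$ has finite $k$-dimensional measure (see~\cite{YC}). Hence $\mathrm{vol}(\cY)<\infty$.

\smallskip
{\it Step 2.--} Given $t\in S$ and a marking, $\|\cdot\|_t$ defines another Euclidean norm on each tangent space of $\cY$. It is upper semi-continuous on the tangent bundle, hence Borel, because a closed representative can be deformed continuously with $(\rho,u)$ by means of a partition of unity. Let $\mathcal V(t)\in(0,+\infty]$ be the total volume of $\cY$ for this metric.

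Two markings differ by an element of $\Aut(\F_n)$, and the corresponding diffeomorphism of $\cY$ maps one metric to the other. So $\mathcal V$ is a well defined function on $S$. Near each $p_i$, Lemma~\ref{lem:hodge}\,(1) gives
\[
\mathcal V(t)\leq\left(\frac{8\pi D^3}{\log(1/|2t|)}\right)^{k/2}\mathrm{vol}(\cY).
\]
By Lemma~\ref{lem:hodge}\,(2) and the connectedness of $S$, the function $\mathcal V$ is finite and continuous on all of $S$. By Lemma~\ref{lem:hodge}\,(3), the volume density at each point of $\cY$ is locally the exponential of a subharmonic function of $t$, so it is subharmonic. Integrating the mean value inequality over $\cY$, we see that $\mathcal V$ is subharmonic. But $\mathcal V$ is positive and tends to $0$ at every puncture of $S$. This contradicts the maximum principle.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:finite}}
We need the following result; see~\cite[Theorem~4.1]{LR}, and~\cite[Theorem~A\,(i)]{DY} for a more general version.

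\begin{thm}[Lasell and Ramachandran]\label{thm:LR}
Let $X$ be a smooth complex projective variety, $Z\subset X$ a connected projective curve, and $\theta$ a finite dimensional semisimple complex representation of $\pi_1(X)$. Suppose that $\theta$ has finite image on the fundamental group of the normalization of each irreducible component of $Z$. Then $\theta$ has finite image on $\pi_1(Z)$.
\end{thm}

Let $\rho\colon\Lambda\to\UU_m$ be irreducible. As in~\cite{LL}, we first extend it projectively to the total space of a family of curves.

\smallskip
{\it Step 1.--} The surface $U=\{(t,z)\in S\times S\,;\,t\neq z\}$ fibers over $S$ with fibers $\Sigma_t$. So $\F_n$ is a normal subgroup of $\Pi=\pi_1(U)$, and conjugation gives a homomorphism $\Pi\to\Aut(\Lambda)$. By Proposition~\ref{pro:rigid}, the stabilizer $\Pi_\rho$ of the conjugacy class of $\rho$ has finite index in $\Pi$. By Schur's lemma, for each $g\in\Pi_\rho$ there is a unique $\theta(g)\in\PU_m$ such that
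\[
\rho(gwg^{-1})=\theta(g)\rho(w)\theta(g)^{-1}\qquad\text{for all } w\in\F_n.
\]
The map $\theta$ is a homomorphism, $\theta(g)$ depends only on the image of $g$ in $\Aut(\Lambda)$, and $\theta_{|\F_n}$ is the projectivization of $\rho$. Embedding $\PU_m$ in a unitary group, we view $\theta$ as a unitary, hence semisimple, representation.

By Selberg's lemma, there is a subgroup $\Pi_1\subset\Pi_\rho$ of finite index such that $\theta(\Pi_1)$ is torsion free. Let $U_1\to U$ be the associated finite cover.

\smallskip
{\it Step 2.--} Let $\overline U$ be the blow-up of $\PP^1(\C)\times\PP^1(\C)$ at the $n$ points $(p_i,p_i)$. Call a connected open set $\cN\subset\overline U$ {\bf small} if $\pi_1(\cN\cap U)$ has finite image in $\Aut(\Lambda)$; this does not depend on base points. We claim that small sets cover $\overline U$.

A point with $t\in S$ has a neighborhood $\cN$ such that $\pi_1(\cN\cap U)$ is trivial or generated by a simple loop around a puncture of $\Sigma_t$. Such a neighborhood is small.

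The fiber above $t=p_i$ is the union of the exceptional curve $E'$ and the strict transform $E''$ of the line $\{t=p_i\}$. In the coordinates of \S\ref{par:family}, these curves have the respective neighborhoods
\[
\cN'=\{|t|<1/4,\ |z|<1\},\qquad\cN''=\{|t|<1/4,\ |t/z|<1/2\}.
\]
The sets $\cN'\cap U$ and $\cN''\cap U$ fiber over a punctured disk, with fibers $\Sigma_t'$ and $\Sigma_t''$, and they share the section $z=3/4$. Let $\gamma$ generate the fundamental group of this section. Their fundamental groups have images $\langle B',\gamma\rangle$ and $\langle B'',\gamma\rangle$ in $\Pi$. The monodromy along $\gamma$ is a Dehn twist around the circle $|z|=1/2$: it fixes $B''$ pointwise and conjugates $a_1$ by $a_2^{\pm1}$. So $\gamma$ normalizes $B'$ and $B''$. Moreover $\gamma^D$ acts trivially on $\Lambda$, since $a_2^D\in K\cap B'$. As $B'$ and $B''$ have finite images in $\Lambda$, the sets $\cN'$ and $\cN''$ are small. This proves the claim.

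\smallskip
{\it Step 3.--} Normalizing $\overline U$ in $U_1$ and resolving singularities, we get a smooth projective surface $X$ and a morphism $q\colon X\to\overline U$ with $q^{-1}(U)=U_1$. Let $\cN_1$ be a connected component of the preimage of a small set. Then $\theta(\pi_1(\cN_1\cap U_1))$ is finite and torsion free, hence trivial. These sets $\cN_1$ cover $X$, so $\theta$ kills the meridians of all curves in $X\setminus U_1$ and descends to $\pi_1(X)$. It is trivial on each $\pi_1(\cN_1)$, which is a quotient of $\pi_1(\cN_1\cap U_1)$.

Let $f\colon X\to\PP^1(\C)$ be the map $t\circ q$, and let $Z$ be a connected component of $f^{-1}(p_1)$. Each irreducible component of $Z$ is mapped by $q$ into $E'$ or $E''$, so it lies in one of the sets $\cN_1$. By Theorem~\ref{thm:LR}, $\theta(\pi_1(Z))$ is finite.

Choose a neighborhood of $Z$ that deformation retracts onto $Z$. By the Stein factorization of $f$, it contains a connected component of $f^{-1}(t)$ for every $t$ close to $p_1$. For a general such $t$, it therefore contains a connected component of $q^{-1}(\Sigma_t)$, whose fundamental group is the normal subgroup $\F_n\cap\Pi_1$ of $\Pi_1$. So $\theta(\F_n\cap\Pi_1)$ is finite, and $\rho$ has finite image in $\PU_m$. Finally, $\det\circ\rho$ has finite image, because each $a_i$ has finite order in $\Lambda$. Hence $\rho(\Lambda)$ is finite. \qed

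\section{Invariant subvarieties}\label{sec:alg}

We now prove Theorem~\ref{thm:alg}. Fix a non-singular generic point $\sigma$ of $Y$ that lies in none of the other images of $Y$ under $\Aut(\F_n)$. Since $Y$ meets $\Epi(\F_n;G)$, genericity gives $W^{\sigma(\F_n)}=W^G$ for every $W$. So $\sigma(\F_n)$ is dense in $G$.

\subsection{Comparison of free factors}
Let $(x_1,\ldots,x_n)$ be any basis of $\F_n$. Denote by $L_j$ the closure of $\sigma(\langle x_k\,;\,k\neq j\rangle)$, by $\fl_j$ its Lie algebra, and by $p_j$ the orthogonal projection of $\fg$ onto $\fl_j^\perp$. This projection commutes with $L_j$.

For $v\in\fl_j$, consider the path
\begin{equation}\label{eq:path}
\sigma_s(x_j)=\exp(sv)\sigma(x_j),\qquad\sigma_s(x_k)=\sigma(x_k)\quad(k\neq j).
\end{equation}
Since $\exp(sv)$ is a limit of words in the $\sigma(x_k)$, $k\neq j$, this path lies in the orbit closure of $\sigma$, hence in the finite union of the images of $Y$. By the choice of $\sigma$, it lies in $Y$ for small $s$.

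\begin{pro}\label{pro:equal}
The Lie algebras $\fl_1,\ldots,\fl_n$ are equal.
\end{pro}

\begin{proof}
Set $\fe_k=\bigcap_{i\neq k}\fl_i$.

\smallskip
{\it Step 1.--} Let $i\neq j$ and $v\in\fl_j$. Apply Lemma~\ref{lem:deform} to the path~\eqref{eq:path} and to the subgroup $\langle x_k\,;\,k\neq i\rangle$. We get $z\in\fl_i^\perp$ such that
\begin{equation}\label{eq:z}
p_i(v)=z-x_jz,\qquad x_kz=z\quad\text{for }k\notin\{i,j\}.
\end{equation}
Since $x_j$ is an isometry,
\[
|p_i(v)|^2=2\langle z-x_jz,z\rangle=2\langle p_i(v),z\rangle=2\langle v,z\rangle .
\]
If $v\in(1-x_k)\fl_j$ for some $k\notin\{i,j\}$, then $v$ is orthogonal to the $x_k$-fixed vector $z$, and so $v\in\fl_i$. Since $(1-x_k)\fl_j$ is also contained in $\fl_j$, we have shown that
\begin{equation}\label{eq:incl}
(1-x_k)\fl_j\subset\fe_k\qquad\text{for all }k\neq j.
\end{equation}

{\it Step 2.--} We claim that $\fl_j=\sum_{k\neq j}\fe_k$. The space $\mathfrak d=\sum_{k\neq j}(1-x_k)\fl_j$ is the orthogonal complement in $\fl_j$ of the $L_j$-fixed vectors. So it is $L_j$-invariant and contains $[\fl_j,\fl_j]$. Modulo $[\fl_j,\fl_j]$, it is the Lie algebra of the subtorus of $L_j^\circ/[L_j^\circ,L_j^\circ]$ generated by the images of the endomorphisms $1-x_k$. Hence $\mathfrak d$ is the Lie algebra of a closed normal subgroup of $L_j$.

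In the quotient by this subgroup the identity component is central, so the commutator subgroup is finite, by Schur's theorem. Dividing again, we get a compact abelian quotient of $L_j$ with Lie algebra $\fl_j/\mathfrak d$. It is the product of the images of the compact groups $\overline{\langle\sigma(x_k)\rangle}$, $k\neq j$. If $\mathfrak t_k$ denotes the Lie algebra of $\overline{\langle\sigma(x_k)\rangle}$, this gives $\fl_j=\mathfrak d+\sum_{k\neq j}\mathfrak t_k$. The claim follows from~\eqref{eq:incl} and from the inclusions $\mathfrak t_k\subset\fe_k\subset \fl_j$.

\smallskip
{\it Step 3.--} Given indices $k$ and $l$, we can choose $h\notin\{k,l\}$, because $n\geq 3$. Then $(1-x_l)\fe_k\subset(1-x_l)\fl_h\subset\fe_l$, by~\eqref{eq:incl}. With Step~2, we obtain $(1-x_l)\fl_j\subset\fe_l$ for all $j$ and $l$, including $l=j$.

Let $i\neq j$ and $v\in\fl_j$. For every $l\neq i$ we have $(1-x_l)v\in\fl_i$, so $p_i(v)$ is fixed by $x_l$. In particular it is fixed by $x_j$. But~\eqref{eq:z} shows that $p_i(v)$ is orthogonal to all vectors fixed by $x_j$. Thus $p_i(v)=0$, and $\fl_j\subset\fl_i$.
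\end{proof}

\subsection{Proof of Theorem~\ref{thm:alg}}
By Proposition~\ref{pro:equal}, the groups $L_j$ have a common identity component $N$. It is normalized by every $\sigma(x_k)$, hence it is normal in $G$. An elementary change of basis leaves one of the subgroups $\langle x_k\,;\,k\neq j\rangle$ unchanged, so $N$ does not depend on the basis. Consequently, the induced homomorphism $\bar\sigma\colon\F_n\to G/N$ has finite image on every free factor of rank $n-1$.

Let $\Gamma\subset\Aut(\F_n)$ be the stabilizer of $Y$, and let $W$ be a faithful representation of $G/N$. If $w\in\ker\bar\sigma$, then $W^{\sigma(\langle w\rangle)}=W$, and genericity gives $\tau(w)\in N$ for all $\tau\in Y$. So $\ker\bar\sigma$ is $\Gamma$-invariant, and the order of $\bar\sigma(B)$ depends only on the $\Gamma$-orbit of the free factor $B$. As $\Gamma$ has finite index, there are finitely many orbits of free factors of rank $n-1$, and these orders are bounded.

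By Theorem~\ref{thm:finite}, the dense subgroup $\bar\sigma(\F_n)$ of $G/N$ is finite. Thus $\fl_j=\fg$ for all $j$, and the velocities of the paths~\eqref{eq:path} span the tangent space of $G^n$ at $\sigma$. Since $\sigma$ is a non-singular point of $Y$, we get $\dim Y=\dim G^n$. So $Y$ is a connected component of $G^n$. \qed

\section{Dynamics}

In this section, we deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:alg}. For $\sigma=(g_1,\ldots,g_n)$ and $h\in G$, we write $\sigma\cdot h=(g_1,\ldots,g_{n-1},g_nh)$. If $h\in\sigma(B_n)$, then $\sigma\cdot h$ lies in the orbit of $\sigma$.

\subsection{Orbit closures}
To prove Assertion~(1), we can replace $G$ by $H_\rho$. Let $X$ be the orbit closure of $\rho$; it is contained in $\Hom_\cO(\F_n;G)$.

\smallskip
{\it Step 1.--} The group $\Aut(\F_n)$ permutes the finitely many irreducible components of the Zariski closure of $X$. Applying Theorem~\ref{thm:alg} to one that contains $\rho$, we see that $X$ is not contained in a thin set. Finite unions of thin sets are thin. So, by compactness,
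\[
X^*=\bigcap_{Z\text{ thin}}\overline{X\setminus Z}
\]
is a non-empty invariant subset of $X$.

\smallskip
{\it Step 2.--} Let $\sigma\in X^*$ and $g\in G^\circ$. We show that $\sigma\cdot g\in X^*$. Fix a thin set $Z$, an open neighborhood $\mathcal U$ of $\sigma$, and an open neighborhood $O\subset G^\circ$ of $g$. We have to find $\tau\in\mathcal U$ and $h\in O$ with $\tau\cdot h\in X\setminus Z$.

Write $Z$ as the zero set of one real polynomial function $P$. As $\tau$ varies, the functions $P_\tau(h)=P(\tau\cdot h)$ stay in a finite dimensional space $E$ of polynomial functions on $G^\circ$. Since $G^\circ$ is connected, no non-zero element of $E$ vanishes on $O$. So evaluation at suitable points $h_1,\ldots,h_r\in O$ is injective on $E$. Injectivity is an open condition: it persists when each $h_i$ varies in a small open set $O_i\subset O$.

Let $Z_{O_i}$ be the thin sets given by Lemma~\ref{lem:open}. Since $\sigma\in X^*$, there is a point $\tau\in X\cap\mathcal U$ outside $Z\cup Z_{O_1}\cup\cdots\cup Z_{O_r}$. Then $P_\tau(1)\neq0$, and $\tau(B_n)$ meets each $O_i$. So $P_\tau(h)\neq0$ for some $h\in\tau(B_n)\cap O$, and $\tau\cdot h\in X\setminus Z$.

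\smallskip
{\it Step 3.--} Permuting the entries, we see that $X^*$ is invariant under right multiplication by $(G^\circ)^n$. So it contains a connected component of $\Hom_\cO(\F_n;G)$. Since $\Aut(\F_n)$ permutes these components transitively, Assertion~(1) follows.

By Lemma~\ref{lem:generic} applied to $H$, we have $H_\rho=H$ for $\mes_{H,\cO}$-almost every $\rho$. Thus Assertion~(2) follows from Assertion~(1).

\subsection{Invariant probability measures}

\begin{lem}\label{lem:measure}
Let $n\geq3$, and let $\mu$ be an invariant probability measure on $G^n$ with $\mu(\Epi(\F_n;G))=1$. Then $\mu$ is a convex combination of the measures $\mes_{G,\cO}$.
\end{lem}

\begin{proof}
{\it Step 1.--} Thin sets have measure zero. Otherwise, choose a thin irreducible set $Y$ of minimal dimension with $\mu(Y)>0$. Two distinct images of $Y$ meet in an algebraic set of smaller dimension, which has measure zero. All images have the same measure, so there are finitely many of them. Since $Y$ meets $\Epi(\F_n;G)$, this contradicts Theorem~\ref{thm:alg}.

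\smallskip
{\it Step 2.--} It follows that $\mu$-almost every $\sigma$ is generic in its component, and then $\overline{\sigma(B_n)}\supset G^\circ$ by Lemma~\ref{lem:generic}. We conclude in the manner of~\cite{Ge08,CDM}. Disintegrate $\mu$ along the projection that forgets the last entry. For each $w\in B_n$, the move $\sigma\mapsto\sigma\cdot\sigma(w)$ preserves $\mu$ and every fiber. So almost every conditional measure is invariant under right translation by $\sigma(B_n)$, hence by its closure, hence by $G^\circ$.

By symmetry, $\mu$ is invariant under right translation by $(G^\circ)^n$. It is therefore a multiple of the Haar measure on each component. Components that lie over the same Nielsen class have the same mass, and the lemma follows.
\end{proof}

Let us prove Assertion~(3). The map $\rho\mapsto H_\rho$, with values in the compact subsets of $G$ endowed with the Hausdorff metric, is Borel: it is the pointwise limit of the continuous maps that send $\rho$ to the image of the words of length $\leq r$. This map is invariant. So an ergodic measure $\mu$ is carried by $\Epi(\F_n;H)$ for a single closed subgroup $H$. By Lemma~\ref{lem:measure} and ergodicity, $\mu=\mes_{H,\cO}$ for some $\cO$.

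Conversely, $\mes_{H,\cO}$ is carried by $\Epi(\F_n;H)\cap \Hom_\cO(\F_n;H)$, so it determines $H$ and $\cO$. By Lemma~\ref{lem:measure}, its normalized restriction to an invariant set of positive measure is again $\mes_{H,\cO}$. So it is ergodic. This completes the proof of Theorem~\ref{thm:main}. \qed

\section{Applications}\label{sec:applications}

\subsection{Proof of Corollary~\ref{cor:stable}}
Every closed subgroup $H$ of $G$ contains a finite subgroup that meets all its components~\cite[Lemme~5.11]{BS}. So $H^\#$ is $m$-linear. By Theorem~\ref{thm:transitive} it has exactly one Nielsen class. We take $c$ large enough to ensure $n\geq3$, and apply Theorem~\ref{thm:main}. \qed

\subsection{Redundancy}

\begin{cor}\label{cor:redundant}
Let $G$ be a connected semisimple compact Lie group, $n\geq3$, and $\rho\in\Epi(\F_n;G)$. Then some free factor of rank $2$ has dense image under $\rho$. In particular, $\rho$ is redundant.
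\end{cor}

\begin{proof}
The pairs that generate a dense subgroup contain a non-empty open subset of $G^2$ (see~\cite[Lemma~1.4]{Ge08}), and the orbit of $\rho$ is dense in $G^n$.
\end{proof}

This answers Question~2.9 of~\cite{Ge24} for semisimple groups. For simple groups, Cohen and Vigdorovich~\cite{CV} had obtained redundancy when $n$ exceeds a polynomial in the rank of $G$, and for all $n\geq 3$ when $G={\mathsf{SO}}_3$. The following elementary example shows that semisimplicity cannot be dropped.

\begin{eg}\label{eg:torus}
Let $G=\R^n/\Z^n$ and $\rho(a_i)=\alpha e_i$, where $\alpha$ is irrational and $(e_i)$ is the standard basis. The image of $\rho$ is dense, but each proper free factor is mapped into a proper subtorus. So $\rho$ is not redundant, although its orbit is dense for $n\geq 3$.
\end{eg}

\subsection{Finite orbits in character varieties}

\begin{cor}
Let $n\geq3$. If the conjugacy class of $\rho\colon\F_n\to\UU_m$ has a finite $\Out(\F_n)$-orbit, then $\rho(\F_n)$ is finite. In particular, the inner automorphisms have finite image in every finite dimensional unitary representation of $\Aut(\F_n)$.
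\end{cor}

\begin{proof}
The orbit closure of $\rho$ lies in a finite union of conjugacy classes, and these are compact. By Theorem~\ref{thm:main}, the component of $H_\rho^n$ through $\rho$ lies in a single class. So every cocycle with values in the Lie algebra $\mathfrak h$ of $H_\rho$ is the coboundary of an element of the Lie algebra of $\UU_m$. By orthogonal projection, it is the coboundary of an element of $\mathfrak h$. Thus $n\dim\mathfrak h\leq\dim\mathfrak h$, and $\mathfrak h=0$.
\end{proof}

Landesman and Litt~\cite{LL} proved the first assertion for all complex representations, unitary or not, of dimension $m<\sqrt{\lfloor n/2\rfloor+1}$. Our proofs of Propositions~\ref{pro:rigid} and~\ref{pro:equal} use compactness, and we do not obtain the analogue of Corollary~\ref{cor:redundant} for Zariski dense representations in complex groups.

\begin{thebibliography}{99}

\bibitem{AG} N. Avni and T. Gelander, \emph{Cosets with constant characteristic polynomial}, arXiv:2609.27204.

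\bibitem{BCFLS} L. Babai, G. Cooperman, L. Finkelstein, E. Luks and \'A. Seress, \emph{Fast Monte Carlo algorithms for permutation groups}, J. Comput. System Sci. 50 (1995), 296--308.

\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem{BPS} M. Boggi, A. Putman and N. Salter, \emph{Generating the homology of covers of surfaces}, arXiv:2305.13109.

\bibitem{BS} A. Borel and J.-P. Serre, \emph{Th\'eor\`emes de finitude en cohomologie galoisienne}, Comment. Math. Helv. 39 (1964), 111--164.

\bibitem{BtD} T. Br\"ocker and T. tom Dieck, \emph{Representations of compact Lie groups}, Springer, 1985.

\bibitem{CDM} S. Cantat, C. Dupont and F. Martin-Baillon, \emph{Rigidity of the dynamics of $\Aut(\F_n)$ on representations into a compact group}, arXiv:2603.09456.

\bibitem{CV} T. Cohen and I. Vigdorovich, \emph{On the maximal size of irredundant generating sets in Lie groups and algebraic groups}, arXiv:2603.09640.

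\bibitem{DY} Y. Deng and K. Yamanoi, \emph{Reductive Shafarevich conjecture}, with an appendix joint with L. Katzarkov, arXiv:2306.03070.

\bibitem{vdD} L. van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge Univ. Press, 1998.

\bibitem{Du} M. J. Dunwoody, \emph{Nielsen transformations}, in Computational problems in abstract algebra, Pergamon, 1970, 45--46.

\bibitem{FT} W. Feit and J. Tits, \emph{Projective representations of minimum degree of group extensions}, Canad. J. Math. 30 (1978), 1092--1102.

\bibitem{Ge08} T. Gelander, \emph{On deformations of $F_n$ in compact Lie groups}, Israel J. Math. 167 (2008), 15--26.

\bibitem{Ge24} T. Gelander, \emph{$\mathrm{Aut}(F_n)$ actions on representation spaces}, J. Algebra (2024); arXiv:2212.11857.

\bibitem{KR} L. G. Kov\'acs and G. R. Robinson, \emph{Generating finite completely reducible linear groups}, Proc. Amer. Math. Soc. 112 (1991), 357--364.

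\bibitem{LS} V. Landazuri and G. M. Seitz, \emph{On the minimal degrees of projective representations of the finite Chevalley groups}, J. Algebra 32 (1974), 418--443.

\bibitem{LL} A. Landesman and D. Litt, \emph{Canonical representations of surface groups}, Ann. of Math. 199 (2024), 823--897.

\bibitem{LR} B. Lasell and M. Ramachandran, \emph{Observations on harmonic maps and singular varieties}, Ann. Sci. \'Ecole Norm. Sup. (4) 29 (1996), 135--148.

\bibitem{YC} Y. Yomdin and G. Comte, \emph{Tame geometry with application in smooth analysis}, Lecture Notes in Math. 1834, Springer, 2004.

\end{thebibliography}

\end{document}
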